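\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\LL}{\mathbb L}
\renewcommand{\P}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\td}{td}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\title[A rationality criterion for intersections of two quadrics]{A rationality criterion for intersections of two quadrics in every dimension}
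\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 14E08. Secondary: 14G12, 14C25, 14M10.}

\begin{document}

\begin{abstract}
Let \(X\subset\P^n\), \(n\ge5\), be a smooth intersection of two quadrics over a field of characteristic \(0\), and assume that its primitive cohomology has no extra endomorphisms. We prove that \(X\) is rational, or even stably rational, only if it contains a line. Over a number field the assumption holds outside a thin set. As an application, a positive proportion of the intersections of two quadrics in \(\P^6_\Q\) are rational at all places but not stably rational over \(\Q\).
\end{abstract}

\maketitle

\section{Introduction}

Let \(X\subset\P^n\) be a smooth complete intersection of two quadrics over a field \(k\), with \(n\geq5\). If \(X\) contains a \(k\)-line, then projection from that line shows that \(X\) is \(k\)-rational \cite[Proposition 2.2]{CTSSD}. Must a \(k\)-rational \(X\) contain a \(k\)-line?

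In dimension \(3\) the answer is yes, by work of Hassett--Tschinkel \cite{HT} and Benoist--Wittenberg \cite{BW} on torsors under the intermediate Jacobian. Frei--Ji \cite{FJ} used this criterion to construct a threefold over \(\Q\) that violates the local-to-global principle for rationality. In dimension \(4\) the answer can be no: Hassett--Koll\'ar--Tschinkel \cite{HKT} showed that a real \(X\subset\P^6\) is rational as soon as \(X(\R)\) is nonempty and connected. The intermediate Jacobian method does not apply to \(X\) beyond dimension \(3\), although Ji--Suzuki \cite{JS} have extended it in part to certain Fano schemes of \(X\). We know of no rationality criterion in the literature for \(n\ge 6\) over general fields, or even over \(\Q\).

We show that the answer is yes in every dimension, and for stable rationality as well, unless the cohomology of \(X\) has extra endomorphisms. Let \(V\) be the primitive middle cohomology of \(X_{\bar k}\). If \(n\) is even, then \(V\) is spanned by differences of classes of linear spaces, and the Galois group of \(k\) acts on it through the Weyl group \(W(D_{n+1})\). If \(n\) is odd, then \(V\) is the first cohomology of the hyperelliptic curve \(C\) that parametrizes rulings of the quadrics containing \(X\) \cite{Reid}. We call \(X\) \emph{non-special} if
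\begin{itemize}
\item \(n\) is even and the Galois representation \(V\) is absolutely irreducible, or
\item \(n\) is odd and \(\End_k(\Jac C)=\Z\).
\end{itemize}

\begin{theorem}\label{thm:main}
Let \(k\) be a field of characteristic \(0\), let \(n\ge5\), and let \(X\subset\P^n_k\) be a non-special smooth complete intersection of two quadrics. The following conditions are equivalent:
\begin{enumerate}
\item \(X\) contains a \(k\)-line.
\item \(X\) is \(k\)-rational.
\item \(X\) is stably \(k\)-rational.
\item \(X\) is retract \(k\)-rational.
\item There is a dominant rational map \(\P^{n-2}_k\dashrightarrow X\) of odd degree.
\item An odd multiple of the diagonal of \(X\) admits a Chow decomposition.
\end{enumerate}
\end{theorem}

Over a number field, the special \(X\) lie in a thin subset of the space of pairs of quadrics. This follows from Hilbert's irreducibility theorem, combined for odd \(n\) with Zarhin's theorem \cite{Zarhin}. So Theorem~\ref{thm:main} applies to \(100\%\) of the intersections of two quadrics in each \(\P^n\). The hypothesis cannot be omitted, as is shown by the real fourfolds of \cite{HKT} and by the stably rational, irrational threefolds of Tschinkel--Zhang \cite[Example 5.2]{TZ}.

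In the example of \cite{FJ}, the failure of the local-to-global principle comes from a Tate--Shafarevich group. Theorem~\ref{thm:main} gives failures of another kind, in which the absence of a real line obstructs rationality over \(\Q\) without obstructing it over \(\R\).

\begin{theorem}\label{thm:example}
Let \(X=Q_1\cap Q_2\subset\P^6_{\Q,[u:v:w:x_1:x_2:x_3:x_4]}\), where
\begin{align*}
Q_1&=2uv+8w^2+2w(x_1+x_2+x_4)+x_1^2+x_2^2+x_3^2,\\
Q_2&=2uw+2vx_3-w^2+x_1^2-x_2^2+x_4^2.
\end{align*}
Then \(X\) is a smooth \(\Q\)-unirational fourfold that is rational over \(\R\) and over every \(\Q_p\), but is not stably rational over \(\Q\). The same holds for a positive proportion of all pairs of integral quadratic forms in \(7\) variables, ordered by height.
\end{theorem}

Browning--Chan--Rome \cite[Theorem 1.1]{BCR} recently proved that, over a number field and for \(n\ge10\), the variety \(X\) contains a line if and only if it does so at every real place. In this range our criterion therefore becomes a condition at the real places.

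\begin{corollary}\label{cor:numberfields}
Let \(k\) be a number field, let \(n\ge10\), and let \(X\subset\P^n_k\) be as in Theorem~\ref{thm:main}. Then \(X\) is \(k\)-rational if and only if it contains a line over every real completion of \(k\). If moreover \(n\) is odd and \(\End_{\bar k}(\Jac C)=\Z\), then \(X\) satisfies the local-to-global principle for rationality.
\end{corollary}

The proof of Theorem~\ref{thm:main} has two parts. The first shows that if \(X\) has a point but no line, then all eigenvalues of a self-correspondence of \(X\), outside the top and bottom degrees, have the same parity (Theorem~\ref{thm:parity}). The second uses a decomposition of the diagonal to build a correspondence from a family of lines, and shows by a trace formula that its eigenvalues cannot all have the same parity.

The first part is modeled on Rost's degree formula \cite{Merkurjev} and on Vishik's work on motives of quadrics \cite{Vishik-connections}. Its main tool is Vishik's symmetric operations in algebraic cobordism \cite{Vishik}, which we iterate to construct divided powers of cycles on the Fano schemes of \(X\). In using the diagonal to obstruct stable rationality we follow Voisin \cite{Voisin} and Colliot-Th\'el\`ene--Pirutka \cite{CTP}, but we need no degeneration.

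\section{Intersections of two quadrics and algebraic cobordism}\label{sec:background}

This section collects the known results that we need. In Sections~\ref{sec:background} and~\ref{sec:zero-cycles} we assume \(k\subset\C\) and use singular cohomology. All cycles are defined over \(k\). We write \(d=n-2\ge3\) for the dimension of \(X=Q_1\cap Q_2\) and \(h\) for the hyperplane class, so that \(\int_Xh^d=4\).

\subsection{Linear spaces and correspondences}
We refer to \cite{Reid} for the following facts. The variety \(X\) is smooth if and only if the determinant of the pencil has \(n+1\) distinct roots in \(\P^1\). We have \(H^*(X,\Q)=\Q[h]\oplus V\) with \(V\subset H^d\), and \(\dim V\) is \(d+3\) for even \(d\) and \(d+1\) for odd \(d\). For \(m<d/2\), the Fano scheme \(F_m\) of \(m\)-planes on \(X\) is smooth and geometrically connected of dimension \((m+1)(d-2m)\).

Let \(S\) be the tautological bundle on \(F_m\), and let \(p\colon\P(S)\to F_m\) and \(q\colon\P(S)\to X\) be the projections. Let \(\sigma_i\) be the \(i\)-th complete symmetric polynomial in the Chern roots of \(S^\vee\), with \(\sigma_i=0\) for \(i<0\). Then
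\begin{equation}\label{eq:cylinder}
p_*q^*(h^j)=\sigma_{j-m}.
\end{equation}

\begin{theorem}[Amer, Springer]\label{thm:amer}
Let \(K/k\) be a field extension. If \(X_K\) has a zero-cycle of odd degree, then it has a \(K\)-point. If it has a cycle of positive dimension and odd degree, then it contains a \(K\)-line.
\end{theorem}

Indeed, the quadric \(Q_1+tQ_2=0\) then contains a point, respectively a line, over \(K(t)\) by Springer's theorem \cite[Section 72]{EKM}. By Amer's theorem \cite{Amer}, this quadric contains an \(m\)-plane over \(K(t)\) only if \(X\) contains one over \(K\). In particular, if \(F_m\) has a zero-cycle of odd degree for some \(m\ge1\), then \(X\) contains a line.

Let \(h_1,h_2\) be the two hyperplane classes on \(X\times X\).

\begin{lemma}\label{lem:cycles}
Assume that \(X\) is non-special.
\begin{enumerate}
\item The class of every cycle on \(X\) lies in \(\Q[h]\). Cycles of dimension at least \(d/2\) have degree divisible by \(4\).
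\item Every \(\rho\in\CH^d(X\times X)\) acts on \(h^i\) by an integer \(a_i(\rho)\) and on \(V\) by an integer \(\beta(\rho)\). The transpose satisfies \(a_i(\rho^t)=a_{d-i}(\rho)\) and \(\beta(\rho^t)=\beta(\rho)\). If \(d\) is even, then \(a_{d/2}(\rho)\equiv\beta(\rho)\pmod4\).
\item The class of a cycle on \(X\times X\) lies in \(\Q[h_1,h_2]\) if its codimension exceeds \(d\), or if its codimension is \(d\) and \(\beta=0\).
\end{enumerate}
\end{lemma}

\begin{proof}
For odd \(d\) the space \(V\) has odd degree, and for even \(d\) it has no Galois invariants. So cycle classes lie in \(\Q[h]\). A cycle class of codimension \(i\le d/2\) is an integer multiple of \(h^i\), by the Lefschetz theorem if \(i<d/2\), and by pairing with a \(d/2\)-plane \(\Lambda\subset X_\C\) if \(i=d/2\). This proves (1). Applying (1) to the pushforwards of \(\rho h_1^j\) and \(\rho h_2^j\) shows that the class of any cycle \(\rho\) on \(X\times X\) lies in \(\Q[h_1,h_2]\oplus(V\otimes V)\).

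Let \(\rho\) have codimension \(d\). For even \(d\), it acts on \(V\) by a scalar by Schur's lemma. For \(d=2g-1\), the variety \(T=F_{g-1}\) is a torsor under \(\Jac C\) \cite[Theorem 1.1]{Wang}, and \(c=p_*q^*\colon V\to H^1(T,\Q)\) is an isomorphism \cite[Chapter 4]{Reid}. The divisor class \(c\circ\rho\circ c^t\) on \(T\times T\) gives a \(k\)-homomorphism from \(\Jac C\) to its dual, which is an isogeny when \(\rho\) is the diagonal. Hence \(\rho\) acts on \(V\) through \(\End_k(\Jac C)\otimes\Q=\Q\). This gives (3).

All the eigenvalues are integers because \(\rho\) preserves integral cohomology, and \(\rho^t\) acts by the adjoint of \(\rho\). Finally, for even \(d\) the integral class \((\rho-\beta)\Lambda\) equals \(\frac14(a_{d/2}-\beta)h^{d/2}\). Pairing it with \(\Lambda\) gives the congruence.
\end{proof}

\subsection{Operations in algebraic cobordism}
Let \(\Omega^*\) be algebraic cobordism \cite{LM}, and let \(\LL=\Omega^*(k)\) be the Lazard ring. For smooth projective \(Y\), the group \(\Omega^*(Y)\) is generated by morphisms \(f\colon Z\to Y\) from smooth projective varieties, and it surjects onto \(\CH^*(Y)\). We write \(\cl(z)\) for the cohomology class of \(z\in\Omega^*(Y)\), and \(N_f=f^*T_Y-T_Z\).

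Let \(B=\Z_{(2)}[b_1,b_2,\dots]\) with \(\deg b_i=i\). Let \(\exp(x)=x+b_1x^2+b_2x^3+\cdots\), with compositional inverse \(\log\). Let \(\td\) be the multiplicative characteristic class given by \(\exp(\lambda)/\lambda\) on a Chern root \(\lambda\). The rule \([f]\mapsto f_*\td(N_f)\) defines a ring homomorphism
\[
\ch\colon\Omega^*(Y)\to H^*(Y,\Q)\otimes B .
\]
It commutes with pullback, sends \(c_1(L)\) to \(\exp(c_1(L))\), and satisfies \(\ch(g_*z)=g_*(\ch(z)\td(N_g))\). By the \emph{coefficients} of \(\ch(z)\) we mean those of the monomials in the \(b_i\). They are classes of cycles. If \(z\in\Omega^c(Y)\), the coefficient of a monomial of degree \(\nu\) has codimension \(c+\nu\), and the constant coefficient is \(\cl(z)\).

Let \(+_\Omega\) be the formal group law of \(\Omega^*\). Quillen's total Steenrod operation \(\St\) is the multiplicative operation with \(\St(x)=x(x+_\Omega t)\) on first Chern classes. It sends \([f]\) to \(f_*\prod(\lambda+_\Omega t)\), where \(\lambda\) runs over the cobordism Chern roots of the virtual bundle \(N_f\).

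\begin{theorem}[{\cite[Theorem 7.1]{Vishik}}]\label{thm:vishik}
For \(z\in\Omega^c(Y)\) there are classes \(\Phi_j(z)\in\Omega^{2c+j}(Y)\), \(j\ge0\), such that
\[
z^2-\St(z)-\frac{t+_\Omega t}{t}\sum_{j\ge0}\Phi_j(z)t^{-j}\ \in\ t\,\Omega^*(Y)[[t]].
\]
\end{theorem}

\begin{corollary}\label{cor:Phi}
Let \(z\in\Omega^c(Y)\) and \(j>0\).
\begin{enumerate}
\item The coefficients of \(2\ch(\Phi_0z)-\ch(z)^2\) and of \(2\ch(\Phi_jz)\) are \(\Z_{(2)}\)-linear combinations of the coefficients of \(\ch(z)\).
\item The class \(-2\cl(\Phi_jz)\) is the coefficient of \(b_1^{c+j}\) in \(\ch(z)\).
\end{enumerate}
\end{corollary}

\begin{proof}
The map \(\ch\) sends \((t+_\Omega t)/t\) to \(\exp(2\log t)/t=2U\) with \(U\in1+tB[[t]]\). So \(2\ch(\Phi_jz)\) is the coefficient of \(t^{-j}\) in \(U^{-1}(\ch(z)^2-\ch\St(z))\), for all \(j\ge0\). We have
\[
\ch\St[f]=f_*\Bigl(\td(N_f)\prod\exp(\lambda+\log t)\Bigr),
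\]
where the \(\lambda\) are now the ordinary Chern roots of \(N_f\). The coefficients of \(\td\) span all polynomials in Chern classes, so (1) follows. Setting every \(b_i=0\) turns \(\ch\St[f]\) into \(\sum_if_*c_i(N_f)\,t^{c-i}\). Since \(c_i\) is the coefficient of \(b_1^i\) in \(\td\), this gives (2).
\end{proof}

We also use Quillen's idempotent. The coefficients of \(\log\) after the first are polynomial generators of \(B\). Let \(\eps\colon B\to B\) be the ring homomorphism that fixes the coefficient \(\ell_s\) of \(x^{2^s}\) for each \(s\) and kills the others.

\begin{lemma}\label{lem:typical}
\begin{enumerate}
\item For \(z\in\Omega^c(Y)\) there is \(w\in\Omega^c(Y)\otimes\Z_{(2)}\) with \(\ch(w)=\eps\ch(z)\).
\item Let \(L\in\LL\) have dimension \(\nu>0\). Then \(\eps\ch(L)\in2B\). If \(\eps\ch(L)\notin4B\), then its coefficient of \(b_1^\nu\) is \(2\) modulo \(4\).
\end{enumerate}
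\end{lemma}

\begin{proof}
We use two standard facts from \cite[Appendix A2]{Ravenel}. By Cartier's theorem, the series \(\varphi=(\eps\exp)\circ\log\) has coefficients in \(\LL\otimes\Z_{(2)}\subset B\). For \(z=[f]\) we may therefore take \(w=f_*\prod\varphi(\lambda)/\lambda\), over the cobordism Chern roots of \(N_f\). This proves (1).

By Hazewinkel's theorem, \(\eps\ch(\LL)\subset\Z_{(2)}[v_1,v_2,\dots]\), where \(2\ell_s=v_s+\sum_{0<i<s}\ell_iv_{s-i}^{2^i}\). By induction \(v_s\equiv2\ell_s\pmod{4B}\). So either \(\eps\ch(L)\in4B\), or \(\nu=2^s-1\) and \(\eps\ch(L)\equiv2\ell_s\pmod{4B}\). The coefficient of \(b_1^\nu\) in \(\ell_s\) is, up to sign, the \(\nu\)-th Catalan number, which is odd for \(\nu=2^s-1\).
\end{proof}

\section{Construction of zero-cycles of odd degree}\label{sec:zero-cycles}

The goal of this section is the following result.

\begin{theorem}\label{thm:parity}
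Assume that \(X\) is non-special, has a \(k\)-point, and contains no \(k\)-line. Then every \(\rho\in\CH^d(X\times X)\) satisfies
\[
a_1(\rho)\equiv a_2(\rho)\equiv\dots\equiv a_{d-1}(\rho)\equiv\beta(\rho)\pmod2.
\]
\end{theorem}

From a correspondence violating these congruences, we will construct a zero-cycle of odd degree on some \(F_m\) with \(m\geq 1\).

\subsection{Divided powers on \(F_m\)}
Fix \(0\le m<d/2\), and put \(r=m+1\) and \(e=d-2m\ge1\), so that \(\dim F_m=re\). For a symmetric polynomial or power series \(P\) in \(x_1,\dots,x_r\), define
\[
\mu(P)=\mu_{r,d}(P)=\frac1{r!}\,\Bigl(\text{coefficient of }(x_1\cdots x_r)^d\text{ in }P\prod_{a\ne b}(x_a^2-x_b^2)\Bigr).
\]
This depends only on the part of \(P\) of degree \(re\). It is integral for integral \(P\): up to sign the product is the square of a Vandermonde determinant, and the \(r!\) terms of one copy contribute equally.

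Now view the \(x_a\) as the Chern roots of \(S^\vee\). The variety \(F_m\) is the zero scheme of a regular section of \((\Sym^2S^\vee)^{\oplus2}\) on the Grassmannian, so its class is \(4^r\prod x_a^2\prod_{a\ne b}(x_a+x_b)\). The integral of \(P\) over the Grassmannian is the coefficient of \((x_1\cdots x_r)^{d+2}\) in \(\frac1{r!}P\prod_{a\ne b}(x_a-x_b)\). Therefore
\begin{equation}\label{eq:integral}
\int_{F_m}P=4^r\mu(P).
\end{equation}

Let \(R=R_{r,d}\) be the ring of symmetric polynomials over \(\Z_{(2)}\), modulo the ideal of those \(P\) with \(\mu(PP')=0\) for all \(P'\). It is a free \(\Z_{(2)}\)-module. Let \(J\subset R\) be the ideal generated by \(2\) and by the \(\sigma_i\) with \(2(i+m)>d\). Note that \(\sigma_e\in J\).

\begin{lemma}\label{lem:divided}
If \(2(i+m)>d\), then \(\sigma_i(x_1^2,\dots,x_r^2)=0\) in \(R\). For \(u\in J\) and \(l\ge1\), the element \(\gamma_l(u)=u^l/l!\) lies in \(J\).
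\end{lemma}

\begin{proof}
By the bialternant formula, every monomial of \(\sigma_i(x^2)\prod_{a<b}(x_a^2-x_b^2)\) is divisible by some \(x_a^{2(i+m)}\). This proves the first claim. Now
\[
\sigma_i(x^2)=(-1)^i\sigma_i^2+2\sum_{j\ge1}(-1)^{i-j}\sigma_{i+j}\sigma_{i-j},
\]
so the square of each generator of \(J\) lies in \(2J\). (The same relations hold on isotropic Grassmannians \cite{BKT}.) Hence \(J\) is stable under \(u\mapsto u^2/2\). Up to a unit of \(\Z_{(2)}\), the element \(\gamma_l(u)\) is the product of the iterates \(u^{2^s}/2^{2^s-1}\) over the powers \(2^s\) in the binary expansion of \(l\).
\end{proof}

\begin{lemma}\label{lem:odd}
The number \(N_r=\mu_{r,d}(\gamma_r(\sigma_e))\) is a unit of \(\Z_{(2)}\).
\end{lemma}

\begin{proof}
We fix \(e\) and induct on \(r\), so that \(d=e+2(r-1)\). Clearly \(N_1=1\). Let \(r\ge2\), and put
\[
P=\gamma_r(\sigma_e-\sigma_{e-1}).
\]
The terms of \(P\) have degrees between \(r(e-1)\) and \(re\), and \(N_r=\mu_{r,d}(P)\). Expanding at infinity shows that, for any monic polynomial \(Z\) of degree \(d+1\), the number \(r!\,\mu_{r,d}(P)\) is the sum of the iterated residues of
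\[
P\prod_{a\ne b}(x_a^2-x_b^2)\Big/\prod_aZ(x_a)
\]
over all \(r\)-tuples of roots of \(Z\). Take \(Z(x)=x^{d-1}(x^2-1)\).

Tuples with two nonzero entries contribute nothing, since the numerator vanishes there. The zero tuple contributes \(\mu_{r,d-2}(P/\prod(x_a^2-1))\) to \(N_r\), and this is zero because \(r(e-1)>r(e-2)\). Now write \(x=(x_1,\dots,x_{r-1})\), \(\Pi=\prod_{a<r}(1-x_a^2)\), and \(\mu'=\mu_{r-1,d-2}\). The remaining tuples contribute \(\frac12\mu'(P(x,1)\Pi)\) and \(\pm\frac12\mu'(P(x,-1)\Pi)\). We have
\[
P(x,1)=\gamma_r(\sigma_e),\qquad P(x,-1)=\gamma_r(\sigma_e-2\eta),\qquad\eta=\sigma_{e-1}-\sigma_{e-2}+\dots\pm1,
\]
where the \(\sigma_i\) are now in \(r-1\) variables. Since \(\mu'\) sees only degree \((r-1)e\), it kills \(\gamma_r(\sigma_e)\Pi\). We obtain
\[
\pm N_r=\sum_{i=1}^r(-1)^i\,\frac{2^{i-1}}{i!}\,\mu'\bigl(\gamma_{r-i}(\sigma_e)\,\eta^i\,\Pi\bigr).
\]
The term \(i=1\) is \(\pm N_{r-1}\). We claim that the other terms are even. Both \(2^{i-1}/i!\) and \(\gamma_{r-i}(\sigma_e)\) lie in \(R'=R_{r-1,d-2}\). By Lemma~\ref{lem:divided},
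\[
\eta^2\equiv\sum_{l<e}\sigma_l(x^2)=\sum_{l\ge0}\sigma_l(x^2)=\Pi^{-1}\pmod{2R'}.
\]
So for \(i\ge2\) we may replace \(\eta^i\Pi\) by \(\eta^{i-2}\). But \(\gamma_{r-i}(\sigma_e)\eta^{i-2}\) has degree at most \((r-2)e\), so \(\mu'\) kills it.
\end{proof}

Let \(Y\) be \(F_m\) or \(F_m\times F_m\). In the first case put \(R_Y=R\), \(J_Y=J\), and \(u_Y=\sigma_e\). In the second put
\[
R_Y=R\otimes R,\qquad J_Y=J\otimes R+R\otimes J,\qquad u_Y=\sigma_e\otimes1+1\otimes\sigma_e.
\]
In both cases \(J_Y\) is stable under \(u\mapsto u^2/2\). Call a class in \(H^*(Y,\Q)\) \emph{tautological} if it is a polynomial in the Chern classes of the tautological bundles. By \eqref{eq:integral}, such a class has a well-defined image in \(R_Y\otimes\Q\). When we say that a class lies in \(J_Y\), or satisfies a congruence modulo \(2R_Y\), we mean that it is tautological and that its image has this property.

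\begin{proposition}\label{prop:zero-cycle}
Suppose that \(z\in\Omega^e(Y)\) satisfies
\[
4\ch(z)\in J_Y\otimes B\qquad\text{and}\qquad4\cl(z)\equiv u_Y\pmod{2R_Y}.
\]
Then \(F_m\) has a zero-cycle of odd degree.
\end{proposition}

\begin{proof}
Put \(z_0=z\) and \(z_{s+1}=\Phi_0(z_s)\in\Omega^{2^{s+1}e}(Y)\), and let \(U_s=4^{2^s}\ch(z_s)\). If \(U_s\in J_Y\otimes B\), then Corollary~\ref{cor:Phi}(1) gives
\[
U_{s+1}\in\tfrac12U_s^2+\tfrac12\,4^{2^s}J_Y\otimes B\ \subset\ \tfrac12U_s^2+2J_Y\otimes B .
\]
So \(U_s\in J_Y\otimes B\) for all \(s\). The map \(u\mapsto u^2/2\) on \(J_Y\) respects congruences modulo \(2R_Y\). Taking constant coefficients, we get
\[
4^{2^s}\cl(z_s)\equiv u_Y^{2^s}/2^{2^s-1}\pmod{2R_Y}.
\]
Write \(\dim Y=le\), so that \(l=r\) or \(l=2r\). Let \(\zeta\) be the product of the \(z_s\) over the powers \(2^s\) in the binary expansion of \(l\). Its image in the Chow ring is a zero-cycle, and \(4^l\cl(\zeta)\equiv\gamma_l(u_Y)\pmod{2R_Y}\). By \eqref{eq:integral}, the degree of \(\zeta\) is the value of \(\mu\), respectively \(\mu\otimes\mu\), on \(4^l\cl(\zeta)\). Modulo \(2\) this is \(N_r\), respectively \(N_r^2\), so it is odd by Lemma~\ref{lem:odd}. Pushing \(\zeta\) forward to \(F_m\) finishes the proof.
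\end{proof}

\subsection{Proof of Theorem~\ref{thm:parity}}
Subtracting a multiple of the diagonal, we may assume that \(\beta(\rho)=0\). Suppose that \(a_i=a_i(\rho)\) is odd for some \(0<i<d\). By Lemma~\ref{lem:cycles}(2) we have \(i\ne d/2\). Let \(m\ge1\) be the largest integer less than \(d/2\) such that \(a_m\) or \(a_{d-m}\) is odd. If only one of the two is odd, replace \(\rho\) by \(\rho+\rho^t\). Then
\begin{equation}\label{eq:shape}
a_m\text{ and }a_{d-m}\text{ are odd, and }a_i\text{ is even for }m<i<d-m.
\end{equation}

Lift \(\rho\) to \(z\in\Omega^d(X\times X)\). After subtracting an \(\LL\)-multiple of a \(k\)-point, we may assume that \(z\) pushes forward to \(0\) in \(\LL\). After multiplying \(\rho\) and \(z\) by an odd integer, Lemma~\ref{lem:typical}(1) gives \(w\in\Omega^d(X\times X)\) with \(\ch(w)=\eps\ch(z)\). In particular \(\cl(w)\) is the class of \(\rho\). By Lemma~\ref{lem:cycles}(3),
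\begin{equation}\label{eq:delta}
\ch(w)=\frac1{16}\sum_{i+j\le d}\delta_{ij}\,h_1^{d-i}h_2^{d-j},\qquad\delta_{ij}=\int_{X\times X}\ch(w)h_1^ih_2^j\in B.
\end{equation}
Here \(\delta_{ij}\) is homogeneous of degree \(d-i-j\), and \(\delta_{i,d-i}=4a_i\).

We will move cobordism classes from \(X\) to a Fano scheme by \(p_*q^*\). The class \(\td(N_p)\) is a polynomial over \(B\) in \(h\) and the Chern classes of \(S\), with leading term \(1\). So by \eqref{eq:cylinder},
\begin{equation}\label{eq:inJ}
p_*\bigl(q^*h^l\cdot\td(N_p)\bigr)\text{ lies in }R\otimes B\text{ for all }l\text{, and in }J\otimes B\text{ if }2l>d.
\end{equation}

\smallskip
\emph{Step 1: every \(\delta_{ij}\) lies in \(2B\).}
Let \(\tilde h_1,\tilde h_2\) be the hyperplane classes in cobordism, and let \(L_{ij}\in\LL\) be the pushforward of \(z\tilde h_1^i\tilde h_2^j\). Since \(\td(-T_X)\in1+hB[h]\), we have
\begin{equation}\label{eq:triangular}
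\eps\ch(L_{ij})\in\delta_{ij}+\sum_{i'+j'>i+j}B\,\delta_{i'j'}.
\end{equation}
The claim follows from Lemma~\ref{lem:typical}(2) by descending induction on \(i+j\), starting from \(\delta_{i,d-i}=4a_i\).

\smallskip
\emph{Step 2: every \(\delta_{ij}\) lies in \(4B\).}
Suppose not, and choose \(\delta_{ij}\notin4B\) with \(i+j\) maximal. By symmetry we may assume \(i\le j\). Lemma~\ref{lem:cycles}(1), applied to the coefficients of \(\mathrm{pr}_{2*}(\ch(w)h_1^i)\), shows that \(j<d/2\). By \eqref{eq:triangular} we have \(\delta_{ij}\equiv\eps\ch(L_{ij})\pmod{4B}\). As \(L_{00}=0\), this forces \(j\ge1\). Put \(\nu=d-i-j>0\). By Lemma~\ref{lem:typical}(2), the coefficient of \(b_1^\nu\) in \(\delta_{ij}\) is \(2\) modulo \(4\).

Let \(x=\mathrm{pr}_{2*}(w\tilde h_1^i)\in\Omega^i(X)\). Then
\[
\ch(x)=\frac14\sum_l\xi_lh^{d-l},\qquad\xi_l\in\delta_{il}+\sum_{i'>i}B\,\delta_{i'l}.
\]
Thus \(\xi_l\in2B\) for all \(l\), \(\xi_l\in4B\) for \(l>j\), and \(\xi_j\equiv\delta_{ij}\pmod{4B}\).

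We now work on \(F_j\), with \(e=d-2j\). The class \(x'=p_*q^*x\in\Omega^{i-j}(F_j)\) satisfies
\[
2\ch(x')=\sum_l\frac{\xi_l}2\,p_*\bigl(q^*h^{d-l}\cdot\td(N_p)\bigr).
\]
By \eqref{eq:inJ}, the terms with \(l>j\) lie in \(2R\otimes B\), and the others lie in \(J\otimes B\). So \(2\ch(x')\in J\otimes B\). Its coefficient of \(b_1^\nu\) has codimension \(i-j+\nu=e\), and the terms with \(l<j\) have codimension greater than \(e\). This coefficient is therefore congruent to \(\sigma_e\) modulo \(2R\).

By Corollary~\ref{cor:Phi}, the class \(\Phi_{d-2i}(x')\in\Omega^e(F_j)\) satisfies both hypotheses of Proposition~\ref{prop:zero-cycle}. So \(F_j\) has a zero-cycle of odd degree, and \(X\) contains a line by Theorem~\ref{thm:amer}. This is a contradiction.

\smallskip
\emph{Step 3: conclusion.}
Let \(Y=F_m\times F_m\) and \(e=d-2m\), and put
\[
w'=(p\times p)_*(q\times q)^*w\in\Omega^e(Y).
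\]
By \eqref{eq:delta} and Step 2, \(4\ch(w)\) is a \(B\)-linear combination of monomials \(h_1^{d-i}h_2^{d-j}\) with \(i+j\le d\). Each of these has an exponent greater than \(d/2\), except for \(h_1^{d/2}h_2^{d/2}\), whose coefficient \(a_{d/2}\) is even. Hence \(4\ch(w')\in J_Y\otimes B\) by \eqref{eq:inJ}. By \eqref{eq:cylinder} and \eqref{eq:shape},
\[
4\cl(w')=\sum_{i=m}^{d-m}a_i\,\sigma_{d-i-m}\otimes\sigma_{i-m}\equiv u_Y\pmod{2R_Y}.
\]
Proposition~\ref{prop:zero-cycle} and Theorem~\ref{thm:amer} again give a line on \(X\), a contradiction. \qed

\section{Proofs of the main results}\label{sec:proofs}

\subsection{A trace formula for families of lines}
Let \(X\) be non-special over \(k\subset\C\), and let \(p\colon\mathcal P\to F_1\) be the universal line. Let \(\pi\colon\mathcal P\times_{F_1}\mathcal P\to F_1\) be the projection. A cycle \(y\in\CH_{d-2}(F_1)\) defines a symmetric correspondence
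\[
\Gamma_y=(q\times q)_*\pi^*y\in\CH^d(X\times X),
\]
which acts by \(x\mapsto q_*p^*(y\cdot p_*q^*x)\). By \eqref{eq:cylinder},
\begin{equation}\label{eq:ai}
4a_i(\Gamma_y)=\int_y\sigma_{i-1}\sigma_{d-i-1}.
\end{equation}
In particular \(a_0(\Gamma_y)=a_d(\Gamma_y)=0\).

\begin{proposition}\label{prop:trace}
The integers \(a_1(\Gamma_y),\dots,a_{d-1}(\Gamma_y),\beta(\Gamma_y)\) are not all odd.
\end{proposition}

\begin{proof}
We compute the intersection number of \(\Gamma_y\) with the diagonal \(\Delta\). The scheme-theoretic preimage of \(\Delta\) in \(\mathcal P\times_{F_1}\mathcal P\) is the relative diagonal \(\mathcal P\). The excess bundle is \(\mathcal N=q^*T_X/T_{\mathcal P/F_1}\), of rank \(d-1\). The excess intersection formula gives
\[
\Gamma_y\cdot\Delta=\int_yp_*c_{d-1}(\mathcal N).
\]
On \(\mathcal P\) the Chern roots of \(S^\vee\) are \(x_1=h\) and \(x_2=\sigma_1-h\). Let \(\mathcal Q\) be the universal quotient bundle. The sequence \(0\to\mathcal N\to\mathcal Q(1)\to\mathcal O(2)^{\oplus2}\to0\) shows that \(c(\mathcal N(-1))\) is the inverse of \((1-x_1)(1-x_2)(1+x_1)^2\). So \(c_{d-1}(\mathcal N)=\sum_jc_j(\mathcal N(-1))x_1^{d-1-j}\) is the part of degree \(d-1\) of \((1-x_1^2)^{-2}(1-x_2)^{-1}\), namely
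\[
E(x_1,x_2)=\sum_{0\le2j\le d-1}(j+1)x_1^{2j}x_2^{d-1-2j}.
\]
Its pushforward is \(p_*E=(E(x_1,x_2)-E(x_2,x_1))/(x_1-x_2)\). We claim that
\begin{equation}\label{eq:identity}
4p_*E=\sum_{i=1}^{d-1}(1+\lambda_i)\sigma_{i-1}\sigma_{d-i-1},\qquad
\lambda_i=\begin{cases}(-1)^i(d+3)&d\text{ even},\\(-1)^{i+1}(d-2i)&d\text{ odd}.\end{cases}
\end{equation}
To check this, multiply both sides by \((x_1-x_2)^2\) and use
\[
(x_1-x_2)^2\sigma_{i-1}\sigma_{d-i-1}=x_1^d+x_2^d-x_1^ix_2^{d-i}-x_1^{d-i}x_2^i .
\]
For \(0<i<d\), the coefficient of \(x_1^ix_2^{d-i}\) is then \(-2(1+\lambda_i)\) on both sides. The two remaining coefficients agree because both sides are symmetric and vanish at \(x_1=x_2\).

Write \(a_i=a_i(\Gamma_y)\) and \(\beta=\beta(\Gamma_y)\). By \eqref{eq:ai} and \eqref{eq:identity}, \(\Gamma_y\cdot\Delta=\sum(1+\lambda_i)a_i\). Comparing with the Lefschetz trace formula, we obtain
\[
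(-1)^d\beta\dim V=\sum_{i=1}^{d-1}\lambda_ia_i .
\]
Since \(a_i=a_{d-i}\), this says that
\begin{align*}
g\beta&=\sum_{i=1}^{g-1}(-1)^i(d-2i)a_i&&\text{if }d=2g-1,\\
\beta-(-1)^ga_g&=2\sum_{i=1}^{g-1}(-1)^ia_i&&\text{if }d=2g.
\end{align*}
Suppose that \(\beta\) and all the \(a_i\) are odd. The first equation gives \(g\equiv g-1\pmod2\). In the second we have \(a_g\equiv\beta\pmod4\), so it gives \(2g\equiv2(g-1)\pmod4\). Both are impossible.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:numberfields}}
The implications \((1)\Rightarrow(2)\Rightarrow(3)\Rightarrow(4)\Rightarrow(6)\) and \((2)\Rightarrow(5)\Rightarrow(6)\) are standard; see \cite[Proposition 2.2]{CTSSD} and \cite[Section 1]{CTP}. Assume (6). This means that
\[
M\Delta=X\times\zeta+Z\quad\text{in }\CH^d(X\times X),
\]
where \(M\) is odd, \(\zeta\) is a zero-cycle, and no component of \(Z\) dominates the first factor. Suppose that \(X\) contains no \(k\)-line. The variety and the decomposition are defined over a finitely generated subfield of \(k\), over which \(X\) is still non-special and has no line. So we may assume \(k\subset\C\). Since \(\zeta\) has degree \(M\), Theorem~\ref{thm:amer} gives a \(k\)-point on \(X\), and Theorem~\ref{thm:parity} applies.

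First we find a divisor that maps rationally to \(F_1\). Let \(\ell=h^{d-1}/4\) be the class of a line. The intersection number of \(Z\) with \(\ell\times h\) is \(M\), so some component \(Z_0\) has odd intersection number with \(\ell\times h\). The \((d-1)\)-cycle \(\mathrm{pr}_{1*}(Z_0\cdot h_2)\) is then nonzero, and it is supported on \(D=\mathrm{pr}_1(Z_0)\). Hence \(D\) is a prime divisor, and this cycle is \(\kappa D\), where \(\kappa\) is the degree of the generic fiber of \(Z_0\to D\) as a curve in \(X_{k(D)}\). Thus \(\kappa\) and \(D\cdot\ell\) are both odd. By Theorem~\ref{thm:amer}, \(X\) contains a line over \(k(D)\).

Let \(\alpha\subset X\times F_1\) be the closure of the graph of the resulting map \(D\dashrightarrow F_1\). Let \(\rho\in\CH^d(X\times X)\) be the composite of \(\alpha\) with the universal line, so that \(\rho\) acts by \(q_*p^*\alpha_*\). The class \(\alpha_*\ell\) is \(D\cdot\ell\) times the class of a point, so \(a_{d-1}(\rho)=D\cdot\ell\) is odd. By Theorem~\ref{thm:parity}, \(a_1(\rho)\) is odd too.

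Now put \(y=\alpha_*h\in\CH_{d-2}(F_1)\). Since \(p_*q^*h=1\), the correspondence \(\Gamma_y\) sends \(h\) to \(q_*p^*y=a_1(\rho)h\). So \(a_1(\Gamma_y)\) is odd. By Theorem~\ref{thm:parity} again, all of \(a_1(\Gamma_y),\dots,a_{d-1}(\Gamma_y),\beta(\Gamma_y)\) are odd. This contradicts Proposition~\ref{prop:trace}, and Theorem~\ref{thm:main} follows.

The first assertion of Corollary~\ref{cor:numberfields} follows from Theorem~\ref{thm:main} and \cite[Theorem 1.1]{BCR}. Under the hypothesis of the second, \(X\) remains non-special over each real completion. If \(X\) is rational at all places, then Theorem~\ref{thm:main} over \(\R\) gives a line at each real place, so \(X\) is \(k\)-rational. \qed

\subsection{Proof of Theorem~\ref{thm:example}}
We begin with a way to recognize non-special fourfolds.

\begin{lemma}\label{lem:nonspecial}
Let \(X\subset\P^6_\Q\) be an intersection of two quadrics. Suppose that the determinant \(f\) of the pencil is irreducible of degree \(7\), and that some real member has signature \((6,1)\). Then \(X\) is non-special and contains no real line.
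\end{lemma}

\begin{proof}
A real quadric of signature \((6,1)\) contains no line, which gives the second claim.

For a root \(\theta\) of \(f\), projection from the vertex of the corresponding cone makes \(X\) a double cover of a smooth quadric fourfold \(Q_\theta\). Let \(v_\theta\in V\) be the pullback of the difference of its two rulings. The covering involution fixes \(v_\theta\) and negates \(v_{\theta'}\) for \(\theta'\ne\theta\). So the \(v_\theta\) form a basis of \(V\), on which the Galois group acts by signed permutations.

As we move through the real pencil from a form of signature \((6,1)\) to its negative, the negative index changes by one at each real root. So \(f\) has at least five real roots, including roots \(\theta,\theta'\) for which \(Q_\theta,Q_{\theta'}\) have signatures \((5,1),(4,2)\). These two quadrics have discriminants of opposite signs, so complex conjugation \(\tau\) acts on \(v_\theta\) and \(v_{\theta'}\) by opposite signs.

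Let \(A\) be a matrix commuting with the Galois action. Its nonzero off-diagonal entries define a Galois-invariant graph on the roots, in which \(\theta\) and \(\theta'\) are not adjacent. If \(f\) has five real roots, then its Galois group is \(S_7\), so the graph has no edges. If \(f\) has seven, then \(\tau\) is diagonal and no edge joins roots at which it has opposite signs. The graph is then disconnected and invariant under a \(7\)-cycle, so again it has no edges. Thus \(A\) is diagonal, and by transitivity it is scalar.
\end{proof}

Let \(Q_1,Q_2\) be as in Theorem~\ref{thm:example}. Completing squares shows that \(Q_1+tQ_2\) is the sum of a hyperbolic plane and the form
\[
q_t=\langle1+t,\ 1-t,\ 1,\ t,\ \phi(t)\rangle,\qquad\phi(t)=8-t-t^4-\frac1{1+t}-\frac1{1-t}-\frac1t .
\]
Up to sign, its determinant is
\[
f(t)=t(1-t^2)\phi(t)=t^7-t^5+t^4-8t^3+6t-1.
\]
Modulo \(2\), the factorization of \(f\) into irreducibles is \((t+1)^2(t^5+t^2+1)\). So if \(f\) is reducible, it has a monic factor of degree at most \(2\). Since \(f(0)=-1\) and \(f(\pm1)=\mp2\), the only candidates are \(t^2+1\) and \(t^2\pm2t-1\). These are excluded by \(f(2)=59\) and \(f(-2)=-29\). Thus \(f\) is irreducible and \(X\) is smooth. As \(\phi(1/2)>0\), the form \(Q_1+\frac12Q_2\) has signature \((6,1)\). By Lemma~\ref{lem:nonspecial} and Theorem~\ref{thm:main}, \(X\) is not stably rational over \(\Q\). It contains the point \(o=[1:0:\dots:0]\), so it is \(\Q\)-unirational \cite[Proposition 2.3]{CTSSD}.

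Next we find lines at the finite places. The lines on \(X\) through \(o\) are parametrized by the curve
\[
x_1^2+x_2^2+x_3^2=x_1^2-x_2^2+x_4^2=0
\]
in \(\P^3\). This genus \(1\) curve has good reduction at every odd prime \(p\), so it has a \(\Q_p\)-point. For \(p=2\), choose \(s\in\Q_2\) with \(s^2=-7\). Then \(X\) contains the line joining \([0:1:0:0:0:0:0]\) and \([0:0:1:-1:s:0:-s]\). So \(X\) is rational over every \(\Q_p\).

For the real place, send \(x\in X\) to the member of the pencil containing the line through \(o\) and \(x\). This makes \(X\) birational to a quadric bundle over \(\P^1\) with smooth projective total space and generic fiber \(q_t=0\) (see \cite[Theorem 3.2]{CTSSD} and \cite{JS}). The real locus of a fiber is empty if the fiber is definite, and is connected otherwise. The form \(q_t\) is definite exactly when \(0<t<1\) and \(\phi(t)>0\). Since \(\phi\) is concave on \((0,1)\), these \(t\) form one interval, so the real locus of the bundle is connected. The number of real components is a birational invariant of smooth projective varieties, so \(X(\R)\) is connected. Hence \(X\) is \(\R\)-rational by \cite[Theorem 1.1]{HKT}.

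It remains to prove the density statement. For a smooth point \(x\) of a fourfold intersection of two quadrics, let \(Z_x\) be the scheme of lines through \(x\). It is cut out by two quadrics in \(\P^3\). Let \(\mathcal U\subset\mathbb A^{56}_{\Z[1/2]}\) be the open set of pairs that define a geometrically integral fourfold on which \(Z_x\) is a smooth curve for general \(x\). Suppose that \(p\) is large and that a pair reduces to a point of \(\mathcal U(\F_p)\). The Lang--Weil estimate gives a smooth \(\F_p\)-point \(x\) with \(Z_x\) a smooth curve. This curve has genus \(1\), so it has an \(\F_p\)-point, and Hensel's lemma gives a \(\Q_p\)-line.

By generic smoothness, \(\mathcal U_\Q\) contains all pairs defining a smooth fourfold. It also contains the singular pair
\[
(uv+x_1^2+x_2^2+x_3^2,\ \ uw+x_1^2-x_2^2+x_4^2).
\]
Since the discriminant hypersurface is irreducible, the complement of \(\mathcal U_\Q\) has codimension at least \(2\). By Ekedahl's sieve \cite[Lemmas 20 and 21]{PS}, a positive proportion of integral pairs satisfy the following conditions:
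\begin{itemize}
\item they reduce into \(\mathcal U\) at every large prime;
\item they are \(p\)-adically close to \((Q_1,Q_2)\) at the finitely many other primes;
\item they lie in a small real open cone around \((Q_1,Q_2)\).
\end{itemize}
Among smooth intersections, the existence of a \(\Q_p\)-line is an open condition, because the relative Fano scheme is smooth. Connectedness of the real locus and the existence of a member of signature \((6,1)\) are also open conditions. So all these pairs define fourfolds that are rational at every place. Outside a set of density zero the determinant is irreducible of degree \(7\), and then the fourfold is not stably \(\Q\)-rational by Lemma~\ref{lem:nonspecial} and Theorem~\ref{thm:main}. Finally, each of these fourfolds has a \(\Q\)-point, since intersections of two quadrics in \(\P^6\) satisfy the Hasse principle when smooth \cite[Theorem 1.1]{P6}. So they are \(\Q\)-unirational. \qed

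\begin{remark}
The preprint \cite{P6} is used only for the unirationality in the last step, and \cite{BCR} only for Corollary~\ref{cor:numberfields}. Theorem~\ref{thm:main} uses the hypothesis on \(X\) only through Lemma~\ref{lem:cycles}. We do not determine which special \(X\) without lines are rational, and we do not treat positive characteristic, where the results on algebraic cobordism quoted above do not apply.
\end{remark}

\end{document}
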